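\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\def\bbr{\mathbb R}
\def\K{\mathcal K}
\def\D{\mathcal D}
\def\M{\mathcal M}
\def\vt{\vartheta}
\def\vp{\varphi}
\def\e{\varepsilon}
\def\del{\delta}
\def\b{\beta}
\def\sig{\sigma}
\def\lam{\lambda}
\def\per{\operatorname{per}}
\def\one{\mathbf 1}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Perimeters of Central Sections]
{Perimeters of Central Sections and Weighted Minkowski-Funk Transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 52A38; Secondary 44A12}
\keywords{Spherical Radon transforms, sections of convex bodies, perimeter, Busemann-Petty problem}

\begin{abstract}
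An origin-symmetric convex body in $\bbr^3$ is determined by the areas of its central sections. Gardner asked whether it is also determined by their perimeters. We show that it is not. There are two smooth origin-symmetric convex bodies of positive curvature, exactly one of which is a body of revolution, whose sections by every plane through the origin have equal perimeters. The proof rests on the analysis of a Minkowski-Funk transform weighted by the curvature of the sections. We also show that the Busemann-Petty problem for surface area has a negative answer in every dimension $n\ge 3$.
\end{abstract}

\maketitle

\centerline{Contents}
\medskip

1. Introduction.

2. Preliminaries.

3. The perimeter transform.

4. Volterra equations and the characteristic determinant.

5. Long cylinders.

6. Bodies with equal perimeters of central sections.

7. Comparison of surface areas.

8. Appendix.

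\section{Introduction}

The volumes of central hyperplane sections determine an origin-symmetric (o.s.) convex body. This theorem of Minkowski and Funk is the starting point of the theory of intersection bodies \cite{Lu}, \cite{G2}. Its monotone version, the Busemann-Petty problem, asks whether smaller sections imply smaller volume. The answer in $\bbr^n$ is affirmative exactly when $n\le 4$; see \cite{G1}, \cite{GKS}, \cite{Z}. The analogous question for sections of a fixed lower dimension motivated Rubin's study \cite{R} of generalized cosine transforms. It has now been settled too, negatively for sections of dimension at least 4 \cite{BZ} and affirmatively for sections of dimensions 2 and 3 \cite{LLX}.

All these results use the fact that the volume of a section is a linear transform of a power of the radial function. Linearity is lost when a section is measured by the size of its boundary, and then even the uniqueness question has remained open. We write $\per$ for the perimeter of a plane convex set, and $S$ for the surface area of a convex set in its own linear span.

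\begin{problem}\label{p1} {\rm \cite[Problem 7.6]{G2}}
Let $K$ and $L$ be o.s. convex bodies in $\bbr^3$ such that
\be\label{eqper}
\per (K\cap \xi^\perp)=\per (L\cap\xi^\perp)\qquad \forall \xi\in S^2 .
\ee
Is $K=L$?
\end{problem}

The partial results known to us are all affirmative. Howard, Nazarov, Ryabogin, and Zvavitch \cite{HNRZ} treated pairs of bodies of revolution, Rusu \cite{Ru} treated analytic deformations of the ball, and Yaskin \cite{Y} proved uniqueness among polytopes. See also the survey \cite{RYZ}. The corresponding comparison problem reads as follows.

\begin{problem}\label{p2}
Let $K$ and $L$ be o.s. convex bodies in $\bbr^n$, $n\ge3$, such that $S(K\cap\xi^\perp)\le S(L\cap\xi^\perp)$ for all $\xi\in S^{n-1}$. Is $S(K)\le S(L)$?
\end{problem}

K\"onig and Koldobsky \cite{KK} gave a negative answer for $n\ge 14$. To our knowledge, the dimensions $3\le n\le 13$ have been open.

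We solve both problems. Let $\K^n_+$ be the class of o.s. convex bodies in $\bbr^n$ with $C^\infty$ boundary and positive Gaussian curvature.

\begin{theorem}\label{main}
There exist $K,L\in\K^3_+$ satisfying (\ref{eqper}) such that $K$ is a body of revolution and $L$ is not.
\end{theorem}

Thus perimeters of central sections do not determine an o.s. convex body even up to congruence. Rotating $L$ about the axis of $K$, we obtain a continuum of distinct bodies with the same perimeters of sections.

\begin{theorem}\label{main2}
For every $n\ge 3$ there exist bodies of revolution $K,L\in\K^n_+$ such that $S(K\cap\xi^\perp)<S(L\cap\xi^\perp)$ for all $\xi\in S^{n-1}$, but $S(K)>S(L)$.
\end{theorem}

{\bf Contents of the paper.} Sections 2--5 contain the analysis needed for Theorem \ref{main}. In Section 3 we show that the derivative of the map ``body $\mapsto$ perimeters of its sections'' is a Fredholm operator. For a body of revolution this operator splits according to the angular frequency. In Section 4 we study the frequency 4. The linearized equation has a two-dimensional space of solutions near the equator, and two conditions must hold for a solution to extend over the poles. This gives a $2\times 2$ determinant.

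Section 5 is the core of the paper. We prove that the determinant takes both signs. For a long cylinder, a certain solution of the linearized equation changes sign along the generator. A slight bend of the generator, placed where this solution is positive or where it is negative, prescribes the sign of the determinant. In Section 6 a degree argument converts this change of sign into an exact solution of (\ref{eqper}). Section 7, which is independent of Sections 4--6, contains the proof of Theorem \ref{main2}. One Sobolev estimate is deferred to the Appendix.

\section{Preliminaries}

\subsection{Notation} The radial function of $K$ is $\rho_K$. Integrals over spheres and great subspheres are taken with respect to probability measures. We write $\D_e(S^{n-1})$ for the space of smooth even functions and $H^\nu_e$ for the Sobolev space of real even functions on $S^2$. The Chebyshev polynomials are defined by $T_m(\cos\vt)=\cos m\vt$, so that $T_4(p)=8p^4-8p^2+1$. For functions on $(0,\infty)$ we put
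\[
(f_1*f_2)(s)=\int_0^s f_1(s-y)f_2(y)\,dy,\qquad \hat f(z)=\int_0^\infty e^{-zs}f(s)\,ds .
\]
Abel's operator $If=\pi^{-1}s^{-1/2}*f$ is injective on locally integrable functions. The letter $C$ denotes constants that may change from line to line.

\subsection{Basic integral transforms} The Minkowski-Funk transform
\[
(Mf)(\xi)=\int_{S^{n-1}\cap\xi^\perp}f(\theta)\,d_\xi\theta
\]
preserves the mean value, annihilates odd functions, and is an automorphism of $\D_e(S^{n-1})$; see \cite[Section 3.1]{R}. For $n=3$ its multiplier on spherical harmonics of even degree $j$ is nonzero and has order $j^{-1/2}$. Hence $M:H^\nu_e\to H_e^{\nu+1/2}$ is an isomorphism.

Let $Z=\{(\theta,\xi)\in S^2\times S^2:\theta\cdot\xi=0\}$. For functions $F,w$ on $Z$ and $f$ on $S^2$ we put
\[
(\M F)(\xi)=\int_{S^2\cap\xi^\perp}F(\theta,\xi)\,d_\xi\theta,\qquad M_wf=\M(w(\theta,\xi)f(\theta)).
\]

\begin{theorem}\label{fio} {\rm \cite[Chapter VI]{GS}, \cite{Q1}}
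Let $w\in C^\infty(Z)$ be positive and even in each variable. Then $M_w$ is an elliptic Fourier integral operator of order $-1/2$ on the projective plane, associated with a canonical diffeomorphism. In particular, $M_w:H^\nu_e\to H_e^{\nu+1/2}$ is a Fredholm operator, and $f\in H_e^\nu$ is smooth whenever $M_wf$ is smooth.
\end{theorem}

\subsection{Reduced determinants} Let $D:X\to Y$ be a Fredholm operator of index zero. A pair of bounded operators $J:X\to\bbr^d$, $E:\bbr^d\to Y$ is a {\it bordering} of $D$ if the map $(\phi,c)\mapsto(D\phi-Ec,J\phi)$ is injective, and therefore invertible. A bordering with $d=\dim\ker D$ always exists, and a bordering of $D$ also serves for all nearby operators. For each $v\in\bbr^d$ the system
\[
D\phi=Ec,\qquad J\phi=v
\]
has a unique solution. The determinant of the map $v\mapsto c$ is the {\it reduced determinant}; it equals 1 if $d=0$. It vanishes if and only if $D$ is not invertible.

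\medskip

{\bf Historical notes.} The reduction of a Radon transform to Abel-type equations, and the moment conditions used in Section 4.2, go back to Cormack \cite{C}. Quinto \cite{Q2} applied this reduction to rotation invariant weights. Non-injective Radon transforms in the plane with positive weights were found by Boman \cite{Bo}; see also \cite{GN}. In those examples the weight is built for the purpose, whereas ours is dictated by a convex body. The degree argument in Section 6 is Krasnosel'skii's \cite{Kr}. Section 7 follows the perturbation scheme of Lutwak \cite{Lu}; cf. \cite[Section 8]{R}.

\section{The Perimeter Transform}

\subsection{Basic properties} Let $V$ be the vector field on $Z$ that rotates $\theta$ about $\xi$ with unit speed. We put
\[
P(\rho)=2\pi\,\M\Big(\sqrt{\rho^2+(V\rho)^2}\Big),\qquad X=H_e^{10},\qquad Y=H_e^{21/2}.
\]
Then $P(\rho_K)(\xi)=\per(K\cap\xi^\perp)$, and $P$ commutes with orthogonal transformations. Although $P$ involves a derivative of $\rho$, it has the same smoothing effect as $M$. The next lemma is proved in the Appendix.

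\begin{lemma}\label{anal}
$P$ is a real analytic map from the set of positive functions in $X$ into $Y$.
\end{lemma}

For $K\in\K^3_+$, let $D_K\phi$ be the derivative of $P(\rho_K(1+\e\phi))$ at $\e=0$. Writing $\rho=\rho_K$ and integrating by parts along great circles, we get
\be\label{var}
D_K=2\pi M_w,\qquad w=\rho^2\,\frac{\rho^2+2(V\rho)^2-\rho V^2\rho}{(\rho^2+(V\rho)^2)^{3/2}}=\rho^2\varkappa ,
\ee
where $\varkappa>0$ is the curvature of the boundary of $K\cap\xi^\perp$. By Theorem \ref{fio}, $D_K:X\to Y$ is a Fredholm operator.

\begin{lemma}\label{reg}
Let $K\in\K^3_+$. If $\rho$ is sufficiently close to $\rho_K$ in $X$ and $P(\rho)$ is smooth, then $\rho$ is the radial function of a body in $\K^3_+$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto spherical harmonics of degree at most $d$, with $d$ so large that $\Pi$ is injective on the kernel of the derivative of $P$ at $\rho_K$. The derivative of $\rho\mapsto(P(\rho),\Pi\rho)$ at $\rho_K$ is injective and has closed range. Hence this map has a smooth local left inverse $\Psi$. For rotations $\gamma$ near the identity,
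\[
\rho\circ\gamma=\Psi\big(P(\rho)\circ\gamma,\,(\Pi\rho)\circ\gamma\big).
\]
The right-hand side is a smooth $X$-valued function of $\gamma$, so $\rho$ is smooth. The curvature is positive because $X\subset C^2(S^2)$.
\end{proof}

\subsection{Bodies of revolution} We write $x=(x',x_n)$, $r=|x'|$, and $t=x_n/r$. For $n=3$, the longitude of $x$ is denoted by $\vp$.

\begin{definition}
A {\rm profile} is an even function $h\in C^\infty(\bbr)$ such that
\[
h>0,\qquad h''\ge0,\qquad g:=h-th'>0 .
\]
It is {\rm capped at} $R_1>0$ if it is a constant multiple of $\sqrt{1+t^2}$ for $t\ge R_1$.
\end{definition}

A capped profile defines the norm $r\,h(x_n/r)$. Its unit ball $K_h$ coincides near the poles with a Euclidean ball centered at the origin, and $K_h\in\K^n_+$ if $h''>0$. Note that $g'=-th''$.

We will twice round off a corner of the maximum of two smooth convex functions $h_1,h_2$ that cross transversally. This is done by replacing $|y|$ in
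\[
\max(h_1,h_2)=(h_1+h_2+|y|)/2,\qquad y=h_1-h_2,
\]
by a smooth convex function equal to $|y|$ outside a small interval. The result is smooth and convex, and its second derivative is positive if $h_1''$ and $h_2''$ are.

Given a profile $h$, an even integer $m\ge0$, and $a>0$, we put
\be\label{W}
(W_m\psi)(a)=(1+a^2)\int_0^a\omega\,T_m(t/a)\,\psi(t)\,\frac{dt}{\sqrt s},
\ee
\be\label{om}
s=a^2-t^2,\qquad \omega=\frac{h\,(g+sh'')}{N^{3/2}},\qquad N=h^2+s\,(g^2+h'^2).
\ee
Here $h,g$ and their derivatives are evaluated at $t$. Let $X_m\subset X$ and $Y_m\subset Y$ be the subspaces of functions of the form $\psi(t)\cos m\vp$ with $\psi$ even.

\begin{lemma}\label{form}
Let $h$ be a capped profile with $h''>0$, let $K=K_h\subset\bbr^3$, and let $\phi=\psi(t)\cos m\vp\in X_m$. On the plane $x_3=a(x_1\cos\vp_0+x_2\sin\vp_0)$ the value of $D_K\phi$ is $4(W_m\psi)(a)\cos m\vp_0$.
\end{lemma}

\begin{proof}
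First let $\vp_0=0$. The boundary of the section is the curve
\[
x(\vt)=e(\vt)/H(\vt),\qquad e=(\cos\vt,\sin\vt,a\cos\vt),\qquad H=h(a\cos\vt).
\]
By (\ref{var}), the first variation of its length is $\int_0^{2\pi}\varkappa\,|x\times x'|\,\phi\,d\vt$. We have $e''=-e$ and $|e\times e'|=\sqrt{1+a^2}$. With $t=a\cos\vt$, this gives
\[
|x\times x'|=\frac{\sqrt{1+a^2}}{H^2},\qquad |x'\times x''|=\frac{H+H''}{H}\,|x\times x'|,\qquad |x'|^2=\frac{N}{H^4},
\]
and $H+H''=g+sh''$. Since $\varkappa=|x'\times x''|/|x'|^3$, we get $\varkappa|x\times x'|=(1+a^2)\omega$. For general $\vp_0$ the same weight is integrated against $\psi(a\cos\vt)\cos m(\vp_0+\vt)$. The result follows by symmetry.
\end{proof}

For a capped profile $h$, consider the path
\be\label{path}
h_\b=(1-\b)\sqrt{1+t^2}+\b h,\qquad 0\le\b\le1 .
\ee
All these profiles are capped at the same $R_1$, and $h_\b''>0$ for $\b<1$. Let $\rho_\b$ and $D_\b$, $0\le\b<1$, be the radial function and the operator (\ref{var}) of the body $K_{h_\b}$. By Lemma \ref{anal}, $D_\b$ is analytic in $\b$, and $D_0=2\pi M$ is invertible. This has two consequences.
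\begin{itemize}
\item[(a)] $D_\b$ has index zero. So do its restrictions $X_m\to Y_m$, and its restrictions to the functions invariant under a group of symmetries of all the bodies $K_{h_\b}$.
\item[(b)] By the analytic Fredholm theorem, the values of $\b$ for which $D_\b$ is not invertible have no accumulation point in $[0,1)$.
\end{itemize}

\section{Volterra Equations and the Characteristic Determinant}

\subsection{Regular solutions} A {\it regular solution} of $W_m\psi=0$ on $[0,b]$ is a continuous function that satisfies this equation for $0<a\le b$ and has an asymptotic expansion at $t=0$ in even powers of $t$.

\begin{lemma}\label{volt}
Let $h$ be a profile and $b>0$.

{\rm (i)} The only regular solution of $W_0\psi=0$ on $[0,b]$ is zero.

{\rm (ii)} For each $v\in\bbr^2$ there is exactly one regular solution $\psi^v$ of $W_4\psi=0$ on $[0,b]$ whose expansion begins with $v_1+v_2t^2$. It is linear in $v$, and the map $h\mapsto\psi^v$ is continuous from $C^\infty[-b,b]$ to $C[0,b]$.
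\end{lemma}

\begin{proof}
STEP 1. Substitute $t=a\cos\vt$ in (\ref{W}), and let $\psi\sim\sum c_it^{2i}$. The coefficient of $a^{2i}$ in $W_m\psi/(1+a^2)$ is
\[
\frac{c_i}{h(0)}\int_0^{\pi/2}\cos^{2i}\vt\,\cos m\vt\,d\vt
\]
plus a linear combination of $c_0,\dots,c_{i-1}$. The integral is nonzero if $2i\ge m$. If $2i<m$, the whole coefficient vanishes, since it is the integral of $\cos m\vt$ against an even polynomial in $\cos\vt$ of degree less than $m$. Thus for $m=0$ the only formal solution is zero, and for $m=4$ there is exactly one for each $(c_0,c_1)=v$.

STEP 2. Put $\tau=t^2$, $A=a^2$, $U(\tau)=\psi(t)/t$, and $\Omega(A,\tau)=\omega\,T_m(t/a)$. Then
\[
F(A):=\frac{2W_m\psi(a)}{1+a^2}=\int_0^A\frac{\Omega(A,\tau)}{\sqrt{A-\tau}}\,U(\tau)\,d\tau .
\]
Applying $I$, changing the order of integration, and differentiating, we obtain
\be\label{second}
(IF)'(B)=\frac{g}{h^2}\,U(B)+\int_0^B\Omega_1(B,\tau)U(\tau)\,d\tau,
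\ee
where $g/h^2$ is evaluated at $\sqrt B$ and
\be\label{om1}
\Omega_1(B,\tau)=\frac1\pi\int_0^1(\partial_A\Omega)(\tau+y(B-\tau),\tau)\sqrt{\frac y{1-y}}\;dy .
\ee
The equation $F=0$ is equivalent to the vanishing of (\ref{second}). Since $T_m(t/a)$ is a polynomial in $\tau/A$, we have $|\partial_A\Omega|\le C/A$. As $\tau+y(B-\tau)\ge yB$, it follows that $|\Omega_1|\le C/B$.

Let $\mathcal C_d$ be the space of continuous functions on $[0,b^2]$ with finite norm $\sup B^{-d}|U(B)|$. The integral operator in (\ref{second}) has norm at most $C/(d+1)$ on $\mathcal C_d$. For large $d$, therefore, the right-hand side of (\ref{second}) defines an invertible operator on $\mathcal C_d$.

Let $\psi_d$ be the formal solution truncated after the term $t^{2d}$. The corresponding function $F$ satisfies $F=O(A^{d+1})$ and $F'=O(A^d)$, so $(IF)'=IF'\in\mathcal C_d$. Hence there is exactly one continuous solution of the form $\psi_d+O(t^{2d+1})$. By uniqueness it does not depend on $d$, and so it is regular. This proves existence and uniqueness. The polynomial $\psi_d$, the function $IF'\in\mathcal C_d$, and the operator (\ref{second}) depend continuously on $h$, which gives the last assertion.
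\end{proof}

By uniqueness, $\psi^v$ is defined on $[0,\infty)$, and its restriction to $[0,b]$ depends only on the restriction of $h$. From now on $W=W_4$.

\subsection{The characteristic determinant} Let $h$ be capped at $R_1$. We put
\[
\lam_j(f)=\int_{R_1}^\infty\frac{f(a)\,da}{a^j\sqrt{1+a^2}},\qquad j=1,3 .
\]
If $\psi$ is bounded and vanishes on $[0,R_1)$, then
\be\label{mom}
\lam_1(W\psi)=\lam_3(W\psi)=0 .
\ee
Indeed, where $h=c\sqrt{1+t^2}$ we have $(1+a^2)\omega=c^{-1}\sqrt{1+a^2}/(1+t^2)$. So (\ref{mom}) follows from Fubini's theorem and
\[
\int_t^\infty\frac{T_4(t/a)\,da}{a^j\sqrt{a^2-t^2}}=t^{-j}\int_0^{\pi/2}\cos^{j-1}\vt\,\cos4\vt\,d\vt=0,\qquad j=1,3.
\]

\begin{definition}
Let $\Lambda_j(h,v)=\lam_j\big(W(\psi^v\one_{[0,R_1]})\big)$. The {\rm characteristic determinant} $\Delta(h)$ is the determinant of the linear map
\[
v\mapsto(\Lambda_1(h,v),\Lambda_3(h,v)).
\]
\end{definition}

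By Lemma \ref{volt} and dominated convergence, $\Delta(h_\b)$ is continuous on the whole path (\ref{path}), including $\b=1$.

\begin{lemma}\label{border}
There is a bordering of $D_\b:X_4\to Y_4$, the same for all $0\le\b<1$, whose reduced determinant is $\Delta(h_\b)$.
\end{lemma}

\begin{proof}
Choose $f_1,f_3\in C_c^\infty(R_1,\infty)$ with $\lam_i(f_j)=\del_{ij}$. In the coordinates of Lemma \ref{form}, put
\[
E(c_1,c_3)=4(c_1f_1(a)+c_3f_3(a))\cos4\vp_0,\qquad J(\psi\cos4\vp)=(\psi(0),\psi''(0)/2).
\]
Suppose that $D_\b\phi=Ec$ and $J\phi=v$. By Theorem \ref{fio}, $\phi=\psi\cos 4\vp$ is smooth, and $W\psi=c_1f_1+c_3f_3$. Hence $\psi=\psi^v$ on $[0,R_1]$, and (\ref{mom}) gives
\[
c_j=\lam_j(W\psi)=\Lambda_j(h_\b,v).
\]
If $v=0$, then $c=0$, so $W\psi=0$ everywhere and $\psi=0$ by Lemma \ref{volt}. Thus $(J,E)$ is a bordering with the stated reduced determinant.
\end{proof}

\subsection{Attaching a cap} Let $h$ be a profile and let $R>0$ satisfy $h'(R)<Rg(R)$. This means that $h/\sqrt{1+t^2}$ has negative derivative at $R$. For small $\del>0$, continue $h$ beyond $R+\del/2$ by the multiple of $\sqrt{1+t^2}$ with the same value there, and round off the corner. We obtain a profile $h^\del$ which equals $h$ on $[0,R]$ and is capped at $R+\del$. On $[R,R+\del]$ the function $g^\del=h^\del-t(h^\del)'$ decreases from $g_-$ to $g_++o(1)$, where
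\[
g_-=g(R),\qquad g_+=h(R)/(1+R^2)>0 .
\]

\begin{lemma}\label{rim}
Let $\psi=\psi^v$ be the regular solution for $h$. Then
\be\label{rim1}
\lim_{\del\to0}\Lambda_j(h^\del,v)=\int_R^\infty\frac{W(\psi\one_{[0,R]})(a)+\psi(R)\,\Gamma(a)}{a^j\sqrt{1+a^2}}\,da,
\ee
where, with $s=a^2-R^2$ and $\bar h=h(R)$,
\be\label{Gam}
\Gamma(a)=\frac{(1+a^2)\,\bar h\,\sqrt s}{R}\;T_4\Big(\frac Ra\Big)\int_{g_+}^{g_-}\frac{dy}{\big[\bar h^2+s\,(y^2+R^{-2}(\bar h-y)^2)\big]^{3/2}} .
\ee
\end{lemma}

\begin{proof}
The regular solution $\psi^\del$ for $h^\del$ equals $\psi$ on $[0,R]$. We claim that $\psi^\del\to\psi(R)$ uniformly on $[R,R+\del]$. In the rest of the proof we omit the superscript $\del$ on $h$ and $g$. On $[R,R+\del]$ the functions $h$, $1/h$, $h'$, $g$, $1/g$ and the integral of $h''$ are bounded uniformly in $\del$.

For $R^2\le\tau\le B\le(R+\del)^2$, formulas (\ref{om}) and (\ref{om1}) give
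\[
\Omega_1(B,\tau)=\frac{h''}{2h^2}+O(1+\del h'').
\]
Regard $g$ as a function of $\tau$, so that $\frac12h''d\tau=-dg$. Put $G(\tau)=\psi^\del/(th^2)$ and $G_0=G(R^2)$. The part of the integral in (\ref{second}) over $(0,R^2)$ is independent of $\del$ and continuous in $B$, and it equals $-g_-G_0$ at $B=R^2$. Since (\ref{second}) vanishes, we get
\[
g(B)G(B)-\int_{R^2}^BG\,dg=g_-G_0+o(1)+O(\del)\sup|G| ,
\]
the supremum being over $[R^2,(R+\del)^2]$. The constant function $G_0$ satisfies the same identity without the error terms. Subtracting and applying Gronwall's inequality with the measure $|dg|$, we obtain
\[
\sup|G-G_0|\le o(1)+C\del\sup|G| .
\]
This proves the claim.

Now consider the contribution of $R\le t\le R+\del$ to $\Lambda_j$. There $N\ge(1+s)/C$. The term $g$ in the numerator of $\omega$ therefore contributes $O(\del)$. In the term $sh''$ we substitute $h''dt=-dg/t$ and $h'=(h-g)/t$. By the claim, its contribution to $W$ tends to $\psi(R)\Gamma(a)$ for each $a>R$, and it is bounded uniformly in $a$ and $\del$. Dominated convergence gives (\ref{rim1}).
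\end{proof}

\section{Long Cylinders}

\subsection{Auxiliary statements} For the cylinder $h\equiv1$, the kernel of $W$ contains the function $k=k_1$ from the family
\[
k_\ell(s)=s^{-1/2}(1+\ell s)^{-3/2},\qquad 1/2\le\ell\le2 .
\]
The next lemma allows us to cancel this factor.

\begin{lemma}\label{ker}
Convolution with $k$ is injective on locally integrable functions. There are functions $Q_0,\dots,Q_3$, continuous in $(\ell,s)$, such that
\[
k_\ell=k+k*Q_0,\qquad s^ik_\ell=k*Q_i\quad(i=1,2,3),
\]
\[
|Q_0|\le C|\ell-1|(1+s)^{-3/2},\qquad |Q_i|\le C(1+s)^{i-2}\quad(i=1,2,3).
\]
Moreover, $Q_2\to1/2$ and $Q_3/s\to1/2$ as $s\to\infty$ and $\ell\to1$.
\end{lemma}

\begin{proof}
STEP 1. The functions $Ik$ and $I(sk)$ are smooth on $[0,\infty)$, with values 1 and 0 at the origin. Applying $\frac d{ds}I$ turns $k*f$ into $f+(Ik)'*f$, a Volterra operator of the second kind. Hence convolution with $k$ is injective, and there is a smooth function $q$ with $sk=k*q$.

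Direct integration gives
\be\label{kid}
(s^2+s)k=\tfrac12\,k*1 .
\ee
Multiplication by $s$ is a derivation with respect to convolution, so $s^2k=k*(q*q+sq)$. Cancelling $k$ in (\ref{kid}), we get
\be\label{ric}
(1+s)q+q*q=\tfrac12 .
\ee
In particular, $q(0)=1/2$. If $q\ge0$ on $[0,s]$, then (\ref{ric}) bounds $q(y)$ by $1/(2+2y)$ there. Hence
\[
(q*q)(s)\le\frac{\log(1+s)}{2(2+s)}<\frac12,
\]
and $q(s)>0$. By continuity, $0<q\le1/(2+2s)$ on $[0,\infty)$.

Differentiating (\ref{ric}) gives $(1+s)|q'|\le\frac32q+q*|q'|$. Also,
\[
q*(1+s)^{-3/2}\le\frac{2+\log(1+s)}{2(2+s)}\le\gamma\,(1+s)^{-1/2}
\]
with an absolute constant $\gamma<1$, because $2+\log y\le2\sqrt y$ for $y\ge1$ and $y^{-1/2}\log y\to0$. Taking the supremum of $(1+s)^{3/2}|q'|$ over bounded intervals, we conclude that $|q'|\le C(1+s)^{-3/2}$.

By (\ref{kid}) and the same identity multiplied by $s$, we have $s^ik=k*q_i$ with
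\[
q_1=q,\qquad q_2=\tfrac12-q,\qquad q_3=\tfrac12(s+q*1)-q_2 .
\]
By scaling, $s^ik_\ell=k_\ell*q_{i,\ell}$, where $q_{i,\ell}(s)=\ell^{1-i}q_i(\ell s)$.

STEP 2. Let $r_\ell(s)=(q(\ell s)-q(s))/s$. By Step 1,
\[
|r_\ell|\le C|\ell-1|(1+s)^{-3/2}.
\]
The identity $sk_\ell=k_\ell*q_{1,\ell}$ shows that $\log(\hat k_\ell/\hat k)$ and $\hat r_\ell$ have the same derivative on $(0,\infty)$. Both tend to zero at infinity, so $\hat k_\ell=\hat k\exp\hat r_\ell$. Thus we can take $Q_0=\sum_{i\ge1}r_\ell^{*i}/i!$. It obeys the stated bound, since
\[
(1+s)^{-3/2}*(1+s)^{-3/2}\le C(1+s)^{-3/2}.
\]
The functions $Q_i=q_{i,\ell}+Q_0*q_{i,\ell}$, $i=1,2,3$, have the remaining properties.
\end{proof}

\subsection{Slightly bent cylinders} Fix a smooth even convex function $\eta$ which vanishes near the origin and has compactly supported $\eta''$. For large $R$, consider the profile
\be\label{bent}
h=1+R^{-2}\eta .
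\ee
Fix $v\in\bbr^2$. Let $\psi_R$ be the regular solution with data $v$ for (\ref{bent}), and let $\psi$ be the one for $h\equiv1$.

\begin{lemma}\label{asy}
We have $\psi(t)=O(t^{-3})$ as $t\to\infty$. Put
\[
\sig_0(v)=\int_0^\infty\eta''\psi\,dt,\qquad \sig_1(v)=\int_0^\infty\psi\,dt .
\]
As $R\to\infty$,
\be\label{as1}
R^3\psi_R(R)\to-\sig_0-\sig_1 ,
\ee
and for each $p\in(0,1)$, with $a=R/p$,
\be\label{as2}
\frac{a^4}{1+a^2}\,W(\psi_R\one_{[0,R]})(a)\to p^{-2}\sig_0+\sig_1 .
\ee
The left-hand side of (\ref{as2}) is bounded in absolute value by $Cp^{-2}$, uniformly for large $R$.
\end{lemma}

\begin{proof}
STEP 1. Consider the following functions of $\tau=t^2\in(0,R^2]$:
\[
u=\frac{g\,\psi_R}{t\,h^2},\qquad \ell=\frac{g^2+h'^2}{h^2},\qquad \kappa=\frac{h''}{g}.
\]
We have $g=1+O(R^{-2})$, $h=1+O(R^{-1})$, and $\ell=1+O(R^{-1})$. The function $\kappa$ is $O(R^{-2})$ and is supported in a fixed bounded interval. Since $a^4T_4(t/a)=\tau^2-6\tau s+s^2$,
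\be\label{conv}
\frac{2a^4}{1+a^2}W(\psi_R\one_{[0,R]})(a)=\int_0^{\min(A,R^2)}(1+\kappa s)\,k_\ell(s)\,(\tau^2-6\tau s+s^2)\,u\,d\tau,
\ee
where $A=a^2$ and $s=A-\tau$. This expression vanishes for $A\le R^2$. Using Lemma \ref{ker} and cancelling $k$, we obtain
\be\label{red}
-A^2u(A)=\int_0^AH(A,\tau)u(\tau)\,d\tau,\qquad 0<A\le R^2,
\ee
\[
H=\tau^2Q_0-6\tau Q_1+Q_2+\kappa\,(\tau^2Q_1-6\tau Q_2+Q_3).
\]
Here the $Q_i$ are evaluated at $(\ell(\tau),A-\tau)$.

STEP 2. Choose $\tau_0>0$ such that $\eta=0$ for $t^2\le\tau_0$. On $(0,\tau_0]$ the function $u$ is integrable and independent of $R$, and $H$ is bounded. The term of $H$ containing $\kappa$ is bounded everywhere, because $s\le R^2$. So for $\tau\ge\tau_0$ and large $R$,
\[
\frac{|H|}{\tau^2}\le\frac C{R(1+s)^{3/2}}+\frac C{\tau(1+s)}+\frac C{\tau^2}\le\frac{1}{4(1+s)^{3/2}}+\frac{C'}{\tau^2}.
\]
Let $\mu(A)=\sup_{\tau_0\le\tau\le A}\tau^2|u(\tau)|$. Then (\ref{red}) gives
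\[
\mu(A)\le C+\frac12\mu(A)+C'\int_{\tau_0}^A\mu(\tau)\tau^{-2}\,d\tau .
\]
By Gronwall's inequality, $\mu$ is bounded uniformly in $R$. Hence
\be\label{dec}
|u(\tau)|\le C\tau^{-1/2}(1+\tau)^{-3/2},\qquad 0<\tau\le R^2 .
\ee
By Lemma \ref{volt}, $u(\tau)\to\psi(t)/t$ pointwise as $R\to\infty$. In particular, $\psi(t)=O(t^{-3})$.

STEP 3. Set $A=R^2$ in (\ref{red}) and use (\ref{dec}). The terms $\tau^2Q_0$ and $\tau Q_1$ contribute $O(R^{-1})$ and $O(R^{-2}\log R)$. The rest of $H$ is bounded and tends to $(1+\eta'')/2$ for each fixed $\tau$. Since $d\tau=2t\,dt$, we get $R^4u(R^2)\to-\sig_0-\sig_1$. This is (\ref{as1}).

Now set $A=R^2/p^2$ in (\ref{conv}), so that $s\ge R^2(p^{-2}-1)$. The integrals of $k_\ell(s)\tau^2|u|$ and $sk_\ell(s)\tau|u|$ are at most
\[
C\int_{A-R^2}^\infty k(s)\,ds\qquad\text{and}\qquad C\int_0^{R^2}\frac{d\tau}{(1+s)(1+\tau)} .
\]
Both are uniformly bounded and tend to zero. The rest of the kernel in (\ref{conv}) is $O(p^{-2})$ and tends to $1+p^{-2}\eta''$ for each fixed $\tau$. This gives (\ref{as2}) and the uniform bound.
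\end{proof}

The functional $\sig_1$ does not depend on $\eta$.

\begin{lemma}\label{nonzero}
The functional $\sig_1$ is not identically zero.
\end{lemma}

\begin{proof}
Let $\psi_1,\psi_2$ be the regular solutions for $h\equiv1$ with data $e_1,e_2$, and let $u_i(\tau)=\psi_i(t)/t$. Taking the Laplace transform in (\ref{conv}) with $\kappa=0$, $\ell=1$, and no truncation, we see that $\hat u_1,\hat u_2$ are linearly independent solutions of
\[
\hat k\,\hat u''-6\hat k'\,\hat u'+\hat k''\,\hat u=0,\qquad z>0 .
\]
Their Wronskian is therefore $c\,\hat k^6$ with $c\ne0$. It has a nonzero limit as $z\to0$, because $\hat k(0)=2$.

By (\ref{dec}), $\hat u_i'=O(|\log z|)$. If $\sig_1\equiv0$, then $\hat u_i(0)=0$, so $\hat u_i=O(z|\log z|)$. The Wronskian would then tend to zero, a contradiction.
\end{proof}

\begin{theorem}\label{sign}
There are profiles $h_+$ and $h_-$, capped at the same $R_1$, such that $\Delta(h_+)>0>\Delta(h_-)$.
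\end{theorem}

\begin{proof}
For large $R$ we attach a cap to (\ref{bent}) at $R$, as in Section 4.3. Put $a=R/p$ and $\zeta=p^{-2}-1$, and replace $y$ by $y/R$ in (\ref{Gam}). Then
\[
\frac{R\,\Gamma(a)}{1+a^2}=\bar h\,T_4(p)\int_{Rg_+}^{Rg_-}\frac{\sqrt\zeta\,dy}{\big[\bar h^2+\zeta(y^2+(\bar h-y/R)^2)\big]^{3/2}} .
\]
As $R\to\infty$, we have $\bar h\to1$, $Rg_+\to0$, and $Rg_-\to\infty$. The expression in brackets tends to $p^{-2}+\zeta y^2$ and is bounded below by a fixed multiple of this limit. Since
\[
\int_0^\infty\frac{\sqrt\zeta\,dy}{(p^{-2}+\zeta y^2)^{3/2}}=p^2,
\]
the quantity $R\,\Gamma(a)/(1+a^2)$ is $O(p^2)$ and tends to $p^2T_4(p)$. Together with Lemma \ref{asy}, this shows that
\[
\frac{a^4}{1+a^2}\Big[W(\psi_R\one_{[0,R]})(a)+\psi_R(R)\Gamma(a)\Big]\to\frac{\sig_0(1-T_4(p))+\sig_1(p^2-T_4(p))}{p^2},
\]
with the majorant $Cp^{-2}$. Substituting $a=R/p$ in (\ref{rim1}), we obtain
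\[
\lim_{R\to\infty}\lim_{\del\to0}R^{2+j}\Lambda_j(h^\del,v)=\int_0^1p^{j-1}\big[\sig_0(1-T_4(p))+\sig_1(p^2-T_4(p))\big]\,dp .
\]
For $j=1$ and $j=3$ the right-hand side equals, respectively,
\[
\frac{16}{15}\,\sig_0+\frac25\,\sig_1\qquad\text{and}\qquad\frac{16}{35}\,\sig_0+\frac{34}{105}\,\sig_1 .
\]
The determinant of these four coefficients is $256/1575$. Consequently,
\be\label{limit}
\lim_{R\to\infty}\lim_{\del\to0}R^8\Delta(h^\del)=\frac{256}{1575}\int_0^\infty\eta''\psi_*\,dt,
\ee
where $\psi_*=\sig_1(e_2)\psi_1-\sig_1(e_1)\psi_2$ and $\psi_1,\psi_2$ are as in Lemma \ref{nonzero}.

The function $\psi_*$ is continuous and independent of $\eta$. It has integral zero, and by Lemma \ref{nonzero} it does not vanish identically. Hence it takes both signs on $(0,\infty)$. Choose $\eta_\pm$ so that, on $(0,\infty)$, the function $\eta_\pm''$ is a nonzero non-negative bump supported where $\pm\psi_*>0$. It remains to apply (\ref{limit}) to $\eta_+$ and $\eta_-$, with a common large $R$ and then a common small $\del$.
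\end{proof}

\section{Bodies with Equal Perimeters of Central Sections}

\begin{proof}[Proof of Theorem \ref{main}]
STEP 1. The profile $h_0=\sqrt{1+t^2}$ is capped at the point $R_1$ of Theorem \ref{sign}. Since $D_0$ is invertible, $\Delta(h_0)\ne0$ by Lemma \ref{border}. Let $h$ be the one of $h_\pm$ for which $\Delta(h)\Delta(h_0)<0$, and consider the path (\ref{path}).

The function $\Delta_4(\b)=\Delta(h_\b)$ is continuous on $[0,1]$ and has opposite signs at the endpoints. By Lemma \ref{border} and property (b) in Section 3.2, it has finitely many zeros. Hence it changes sign at some $\b_0\in(0,1)$. Also by (b), $D_\b$ is invertible for $\b\ne\b_0$ near $\b_0$.

STEP 2. Other frequencies may degenerate at $\b_0$ as well. For $m=8,12,\dots$, choose a bordering of $D_{\b_0}:X_m\to Y_m$ whose size $d$ is the dimension of the kernel. Let $\Delta_m(\b)$ be the reduced determinant for $\b$ near $\b_0$. For $m=4$ we keep the bordering of Lemma \ref{border}. On $X_0$ the operator $D_{\b_0}$ is invertible, by Theorem \ref{fio}, Lemma \ref{volt}(i), and (a). Since $\ker D_{\b_0}$ is finite-dimensional, all but finitely many $\Delta_m$ are identically 1.

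Fix the largest $m$ for which $\Delta_m$ changes sign at $\b_0$. Let $\widetilde X\subset X$ and $\widetilde Y\subset Y$ consist of the functions invariant under the reflections $x_2\mapsto-x_2$, $x_3\mapsto-x_3$ and the rotation by $2\pi/m$ about the $x_3$-axis. These are the closed sums of the spaces $X_{jm}$ and $Y_{jm}$, $j\ge0$. The direct sum $(J,E)$ of the chosen borderings is a bordering of $D_\b:\widetilde X\to\widetilde Y$ for $\b$ near $\b_0$. Its reduced determinant is
\[
\widetilde\Delta(\b)=\prod_{j\ge1}\Delta_{jm}(\b).
\]
By the choice of $m$, this product changes sign at $\b_0$.

STEP 3. The map
\[
\Phi(\b,\phi)=P(\rho_\b(1+\phi))-P(\rho_\b)
\]
is analytic near $(\b_0,0)$ and takes $\widetilde X$ into $\widetilde Y$. By the implicit function theorem, the system
\[
\Phi(\b,\phi)=Ec,\qquad J\phi=v
\]
has a smooth solution $\phi(\b,v)$, $c(\b,v)$ for $(\b,v)$ near $(\b_0,0)$. Both components vanish at $v=0$, and $\det\partial_vc(\b,0)=\widetilde\Delta(\b)$.

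Suppose that, for some small $\e>0$, we had $c(\b,v)\ne0$ whenever $|\b-\b_0|\le\e$ and $0<|v|\le\e$. The Brouwer degree of $c(\b,\cdot)$ on the ball $|v|\le\e$ would then be independent of $\b$. It would also equal the sign of $\widetilde\Delta(\b)$ for $\b\ne\b_0$, which is impossible. Hence there are pairs $(\b,\phi)$, arbitrarily close to $(\b_0,0)$ in $\bbr\times\widetilde X$, with
\[
\Phi(\b,\phi)=0,\qquad\phi\ne0 .
\]

STEP 4. Take such a pair and put $K=K_{h_\b}$. By Lemma \ref{reg}, applied at $\rho_{\b_0}$, the function $\rho_\b(1+\phi)$ is the radial function of a body $L\in\K^3_+$. The equation $\Phi(\b,\phi)=0$ is (\ref{eqper}).

Since $D_{\b_0}$ is invertible on $X_0$, the only small zero of $\Phi(\b,\cdot)$ in $X_0$ is $\phi=0$. Thus $L$ is not invariant under all rotations about the $x_3$-axis. It is, however, invariant under the rotation by $\pi/2$, because $4$ divides $m$. If $L$ had another axis of revolution, it would therefore have two, and so would be a ball. This is excluded, and $L$ is not a body of revolution.
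\end{proof}

The proof establishes existence but does not give $L$ explicitly. It also leaves the following questions unanswered.

\medskip

\noindent{\bf Open problem.} {\it Can the body $K$ in Theorem \ref{main} be a Euclidean ball? For $n\ge4$, do the surface areas of central hyperplane sections determine an o.s. convex body in $\bbr^n$?}

\section{Comparison of Surface Areas}

In this section $n\ge3$. For a body with radial function $e^u$, the surface areas of the body and of its section by $\xi^\perp$ are fixed positive multiples of
\[
\mathcal S(u)=\frac1{n-1}\int_{S^{n-1}}e^{(n-1)u}\sqrt{1+|\nabla u|^2}\,d\theta,
\]
\[
\mathcal P(u)(\xi)=\frac1{n-2}\int_{S^{n-1}\cap\xi^\perp}e^{(n-2)u}\sqrt{1+|\nabla u|^2-(\xi\cdot\nabla u)^2}\,d_\xi\theta .
\]
Let $\mathcal S'$ and $\mathcal P'$ be their derivatives at $u$. If $u=0$ on a set that is the closure of its interior and contains the support of $\phi$, then
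\be\label{cap}
\mathcal S'\phi=\int_{S^{n-1}}\phi\,d\theta,\qquad\mathcal P'\phi=M\phi .
\ee
For a body in $\K^n_+$, monotonicity of surface area under inclusion shows that $\mathcal P'\phi\ge0$ when $\phi\ge0$.

\begin{proof}[Proof of Theorem \ref{main2}]
We work with even zonal functions of the polar angle $\vt\in[0,\pi/2]$.

STEP 1. Intersect the unit ball with the ellipsoid $3r^2+x_n^2\le c$, choosing $c$ so that the edge lies at $\vt=\pi/4+\del/2$. Round off the edge within $\pi/4<\vt<\pi/4+\del$. This gives a body of revolution $L\in\K^n_+$. The function $u=\log\rho_L$ vanishes for $\vt\le\pi/4$ and has a uniformly bounded derivative. Moreover,
\[
u'=-\tfrac12+O(\del)\qquad\text{on }[\pi/4+\del,\pi/4+2\del].
\]
Let $\chi$ be a smooth function which increases from 0 to 1 on $[\pi/4-\del,\pi/4]$, equals 1 on $[\pi/4,\pi/4+\del]$, decreases to 0 on $[\pi/4+\del,\pi/4+2\del]$, and vanishes elsewhere. Let $c_n>0$ be the density of $d\theta$ with respect to $d\vt$ at $\pi/4$.

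As $\del\to0$, only the terms containing $u'\chi'$ survive in the first variations. Thus
\[
\mathcal S'\chi=\frac1{n-1}\int_{S^{n-1}}\frac{u'\chi'}{\sqrt{1+u'^2}}\,d\theta+O(\del)\to\frac{c_n}{(n-1)\sqrt5}.
\]
Put $f=\mathcal P'\chi$. To integrate $f$, fix $\theta$ and integrate first over $\xi\perp\theta$. Then $|\nabla u|^2-(\xi\cdot\nabla u)^2=bu'^2$, where $b=1-y_1^2$ and $y$ is uniformly distributed on $S^{n-2}$. The mean of $b$ is $(n-2)/(n-1)$, and $b<1$ almost everywhere. Therefore
\[
\int_{S^{n-1}}f\,d\xi\to\frac{c_n}{n-2}\int_{S^{n-2}}\frac{b\,dy}{\sqrt{4+b}}>\frac{c_n}{(n-1)\sqrt5}.
\]
Furthermore, $0\le f\le\mathcal P'1\le C$, and $f(\xi)=0$ for $|\xi_n|>\sin(\pi/4+2\del)$. So the region $|\xi_n|\ge1/\sqrt2$ contributes $O(\del)$ to the integral of $f$. We can now fix $\del$ and a smooth even zonal function $0\le\zeta\le1$, supported in $|\xi_n|<1/\sqrt2$, such that
\be\label{gap}
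\int_{S^{n-1}}\zeta f\,d\xi>\mathcal S'\chi .
\ee

STEP 2. Let $\phi_1=M^{-1}(\zeta f)$. This function is smooth, even, and zonal. Regarding it as a function of $\theta_n$, we have
\[
(M\phi_1)(\xi)=C\,y^{3-n}\int_0^y\phi_1(x)(y^2-x^2)^{(n-4)/2}\,dx,\qquad y=\sqrt{1-\xi_n^2}.
\]
The left-hand side vanishes for $y\le1/\sqrt2$. By injectivity of fractional integration, $\phi_1=0$ for $|\theta_n|\le1/\sqrt2$. Thus (\ref{cap}) applies to $\phi_1$, and (\ref{gap}) gives
\[
\mathcal P'(\phi_1-\chi)=(\zeta-1)f\le0,\qquad\mathcal S'(\phi_1-\chi)>0 .
\]
Since $\mathcal P'1>0$, subtracting a small positive constant from $\phi_1-\chi$ yields a function $\phi$ with $\mathcal P'\phi<0$ everywhere and $\mathcal S'\phi>0$. For small $\e>0$, the body $K$ with radial function $e^{u+\e\phi}$ belongs to $\K^n_+$ and has the required properties.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{anal}]
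STEP 1. For $b\in C^4(Z)$ and $f\in L^2(S^2)$,
\be\label{wt}
\|M_bf\|_{H^{1/2}}\le C\|b\|_{C^4}\|f\|_{L^2}.
\ee
Indeed, extend $b$ to $S^2\times S^2$ and expand it in orthonormal spherical harmonics, $b=\sum b_{j,i}(\theta)Y_{j,i}(\xi)$. Then
\[
M_bf=\sum Y_{j,i}\,M(b_{j,i}f).
\]
We have $\|b_{j,i}\|_\infty\le C(1+j)^{-4}\|b\|_{C^4}$ and $\|Y_{j,i}\|_{C^1}\le C(1+j)^{3/2}$. There are $2j+1$ harmonics of degree $j$, and $M:L^2\to H^{1/2}$ is bounded. Summation gives (\ref{wt}).

STEP 2. Let $\rho_0\in X$ be positive. Choose a ball $\mathcal U$ about $\rho_0$ in the complexification of $X$ on which the real part of $\rho^2+(V\rho)^2$ stays bounded away from zero. Then $P(\rho)(\xi)$ is holomorphic on $\mathcal U$ for each $\xi$. Point evaluations span a dense subspace of the dual of $Y$. It therefore suffices to show that $P(\mathcal U)$ is bounded in the complexification of $Y$. By approximation we may assume that $\rho$ is smooth.

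Infinitesimal rotations commute with $V$ and $\M$. We must bound $\partial^\alpha P(\rho)$ in $H^{1/2}$, where $\partial^\alpha$ is a product of at most 10 infinitesimal rotations. By the chain rule, this function is a sum of terms
\[
\M\Big(F(\rho,V\rho)\prod_iV^{\e_i}\partial^{\alpha_i}\rho\Big),\qquad\e_i\in\{0,1\},\qquad\sum_i|\alpha_i|\le10,
\]
with $F$ analytic. Order the factors so that $|\alpha_1|$ is largest, and recall that $H^{10}\subset C^7$.

If $|\alpha_1|\le8$, then $V^{\e_1}\partial^{\alpha_1}\rho$ is bounded in $H^1(Z)$. All other factors are bounded in $C^1(Z)$, since $|\alpha_i|\le5$ for $i\ge2$. The operator $\M:H^1(Z)\to H^1(S^2)$ is bounded, so the term is bounded in $H^1$.

If $|\alpha_1|\ge9$, the product $b$ of the other factors involves at most two derivatives of $\rho$, and so is bounded in $C^5(Z)$. Put $f=\partial^{\alpha_1}\rho$, which is bounded in $L^2$. The term equals $M_bf$ if $\e_1=0$. If $\e_1=1$, integration by parts along great circles shows that it equals $-M_{Vb}f$. In both cases (\ref{wt}) applies.
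\end{proof}

\end{document}
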